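\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{On the pair correlation of eigenvalues for ellipsoids of revolution and non-quadratic integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We prove the pair correlation form of the Berry--Tabor conjecture for every ellipsoid of revolution other than the sphere. This follows from an asymptotic formula for the close pairs of values of a non-quadratic homogeneous function at lattice points, which needs no Diophantine condition.

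\section{Introduction}

Let $M$ be a closed Riemannian surface with integrable geodesic flow, and let $\lambda_1\le\lambda_2\le\cdots$ be its Laplace eigenvalues, with the multiplicities forced by symmetry removed. By Weyl's law,
\begin{equation}
\#\{j:\lambda_j\le X\}\sim\varrho X
\end{equation}
for some $\varrho>0$. For $a<b$ put
$$P(X;a,b):=\#\{(i,j):\ i\ne j,\ \lambda_i\le X,\ a<\lambda_i-\lambda_j<b\}.$$
Berry and Tabor \cite{BT} conjectured that, apart from degenerate cases such as the round sphere, the $\lambda_j$ behave locally like the points of a Poisson process. For pairs of eigenvalues the conjecture reads
\begin{equation}\label{BT}
P(X;a,b)\sim\varrho^2(b-a)X .
\end{equation}

\subsection{Flat tori: the Oppenheim problem}

The eigenvalues of a flat torus are the values of a positive binary quadratic form at integer points. Sarnak \cite{Sa} proved \eqref{BT} for almost all flat tori. Eskin, Margulis and Mozes \cite{EMM2} proved it under an explicit Diophantine condition, through the quantitative Oppenheim conjecture in signature $(2,2)$. Some such condition is necessary. Lindenstrauss, Mohammadi and Wang \cite{LMW} obtained a power saving.

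Tori with magnetic flux were treated by Marklof \cite{Ma} and by Margulis and Mohammadi \cite{MM}, and three-dimensional boxes recently by Kim, Marklof and Welsh \cite{KMW}. Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} evaluated the triple correlation on average over flat tori. In all these works the eigenvalues are values of a quadratic polynomial.

\subsection{Non-quadratic systems}

For a curved surface the quadratic form is replaced by a function $F$, homogeneous of degree $2$, which expresses the energy in action variables. For surfaces of revolution this is a theorem of Colin de Verdi\`ere \cite{CdV}, and Bleher \cite{Bl} used it to find the limit distribution of the error term in Weyl's law.

Much less is known at the scale of the mean spacing. Sinai \cite{Si} and Major \cite{Maj} obtained Poisson statistics when the curve $F=1$ is random and rough. Cheng, Lebowitz and Major \cite{CLM} studied smooth ovals with a random shift. For a fixed smooth $F$ whose level curve has non-zero curvature, Huang's theorem on rational points near hypersurfaces \cite{Hu} gives the upper bound $O(X^{1+\varepsilon})$ for the number of close pairs. For sums of two powers this bound is due to Robert and Sargos \cite{RS}. We know of no published proof of \eqref{BT} for a given curved closed surface.

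The aim of this paper is to prove \eqref{BT} for ellipsoids of revolution, and its analogue for a general analytic $F$. The function $F(v)-F(w)$ has no continuous group of linear symmetries, so we work with its osculating quadratic forms. These vary from point to point, and their variation takes the place of the Diophantine condition in \cite{EMM2}.

The results are stated in Section 2. Section 3 describes the spectrum of an ellipsoid of revolution and writes the sum over pairs as an integral over a family of lattices. Section 4 contains the lemmas, and Section 5 the proofs of the theorems.

{\bf Notations.} $|B|$ is the Lebesgue measure of $B$, and $\Av_B$ is the mean over $\theta\in B$. A plane is a two-dimensional linear subspace of $\R^4$. We put $G={\rm SL}_4(\R)$ and $\Gamma={\rm SL}_4(\Z)$. Implied constants may depend on the function $F$, the lattice $\Delta$, the test functions, the fixed exponents, and the compact set in which $\theta$ varies.

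\section{Main results}

For $c>0$ let $M_c$ be the surface $x^2+y^2+z^2/c^2=1$ in Euclidean space. The angular momenta $m$ and $-m$ give equal eigenvalues. We therefore let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues, with multiplicity, of the Laplacian on functions even in $y$. Then $\varrho={\rm area}(M_c)/8\pi$.

\medskip
{\bf Theorem 1.} {\it For every $c\ne1$ and all $a<b$, the spectrum of $M_c$ satisfies \eqref{BT}.}
\medskip

Let $\cO\subset\R^2\setminus\{0\}$ be a connected open cone. We call $F:\cO\to(0,\infty)$ {\it admissible} if it is real analytic, $F(tv)=t^2F(v)$ for $t>0$, and

(i) the Hessian of $F$ is non-singular at every point of $\cO$;

(ii) there is no $2\times2$ matrix $A\ne0$ with $dF_v(Av)=0$ for all $v\in\cO$.

\noindent Condition (i) says that the curve $F=1$ has non-zero curvature. Condition (ii) says that it is not an orbit of a one-parameter linear group. When $\cO=\R^2\setminus\{0\}$, condition (ii) excludes only the quadratic forms.

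For $\xi=(v,w)\in\cO\times\cO$ put $\Phi(\xi)=F(v)-F(w)$. Let $\Delta$ be a lattice in $\R^4$. A subspace is {\it rational} if it is spanned by vectors of $\Delta$. A point $\xi\in\Delta$ is {\it trivial} if it lies in a rational plane on which $\Phi$ vanishes identically near $\xi$. For example, the points $(v,v)$ of $\Z^4$ are trivial.

\medskip
{\bf Theorem 2.} {\it Let $F$ be admissible and let $\psi$ be continuous with compact support in $\cO\times\cO\times\R$. Put $\psi_R(\xi)=\psi(v/R,w/R,\Phi(\xi))$, and $\psi_R=0$ outside $\cO\times\cO$. Then for every lattice $\Delta$, as $R\to\infty$,}
\begin{equation}\label{main}
\sum_{\substack{\xi\in\Delta\\ \xi\ {\rm not\ trivial}}}\psi_R(\xi)=\frac1{{\rm covol}(\Delta)}\int_{\R^4}\psi_R(\xi)\,d\xi+o(R^2).
\end{equation}

{\bf Corollary.} {\it Let $F$ be admissible, let $\cS\subset\cO$ be a sector of positive angle which is closed in $\R^2\setminus\{0\}$, and let $\varrho$ be the area of $\{v\in\cS:F(v)\le1\}$. Then}
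$$\#\{v,w\in\cS\cap\Z^2:\ F(v)\le X,\ F(v)-F(w)\in(a,b)\setminus\{0\}\}\sim\varrho^2(b-a)X .$$

{\bf Remark.} The Corollary applies in the whole plane to every analytic oval of positive curvature around the origin, except the centred ellipses. An example is $F=(x^4+x^2y^2+y^4)^{1/2}$. It also applies to $F=(x^k+y^k)^{2/k}$ for every real $k\ne0,1,2$, in closed sectors of the open first quadrant. Our proof gives no rate of convergence. It does not give the distribution of consecutive gaps.

\section{Background and the lattice expression of the sum over pairs}

\subsection{The spectrum of an ellipsoid of revolution}

Let $r$ be the distance to the axis and $ds$ the element of length on a meridian of $M_c$. Along a meridian $r$ has one critical point, a non-degenerate maximum. By \cite[Section 6]{CdV} (see also \cite{Bl}), the eigenvalues of angular momentum $m$ are
\begin{equation}\label{spec}
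F(v)+F_0(v)+O(|v|^{-1}),\qquad v=(m,l+\tfrac12),\quad l\in\Z,\ l\ge|m|.
\end{equation}
Here $F$ and $F_0$ are smooth and homogeneous, of degrees $2$ and $0$, on the cone $\{|v_1|\le v_2\}\setminus\{0\}$. The curve $F=1$ is the graph of
\begin{equation}\label{action}
I(\mu)=|\mu|+\frac1\pi\int_{r\ge|\mu|}\sqrt{1-\mu^2/r^2}\,ds,\qquad|\mu|\le1 .
\end{equation}
The sequence $(\lambda_j)$ consists of the numbers \eqref{spec} with $m\ge0$.

\medskip
{\bf Lemma 3.1.} {\it If $c\neq1$, then $F$ extends to an admissible function on an open cone containing $\{|v_1|\le v_2\}\setminus\{0\}$. If $A\in{\rm GL}_2(\R)$ and $F\circ A=F$ on a non-empty open set, then $A={\rm diag}(\pm1,1)$.}

\begin{proof}
Put $k=c^2-1$, $S(t)=\sqrt{1+kt}$ and $E(t)=k/(1+S(t))$. With $r=\cos\phi$ we have $ds=S(r^2)\,d\phi=(1+r^2E(r^2))\,d\phi$. Differentiate \eqref{action} and substitute $\sin\phi=\sqrt{1-\mu^2}\sin\omega$. With $S$ and $E$ evaluated at $t=\cos^2\omega+\mu^2\sin^2\omega$, we get
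$$I'(\mu)=-\frac\mu\pi\int_0^\pi E\,d\omega,\qquad I(\mu)-\mu I'(\mu)=\frac1\pi\int_0^\pi S\,d\omega,$$
$$I''(\mu)=-\frac1\pi\int_0^\pi E\,\Big\{1-\frac{k\mu^2\sin^2\omega}{S(1+S)}\Big\}\,d\omega .$$
Since $S^2=c^2\cos^2\omega+(1+k\mu^2)\sin^2\omega$, the function $I$ continues to an even analytic function on the interval $1+k\mu^2>0$. As $0\le\mu^2\sin^2\omega\le t$ and $kt=S^2-1$, the factor in braces lies between $1$ and $1/S$. Hence $I''\ne0$ and $I-\mu I'>0$. So $F$ extends analytically to an open cone and satisfies (i).

Let $\mathcal C$ be the graph of $I$ over this whole interval. If $k>0$, the interval is $\R$, and Fatou's lemma gives $I'(\mu)\to-\infty$ as $\mu\to\infty$. If $k<0$, then $I'$ stays bounded and $I''\to\infty$ at the endpoints $\pm\mu_*$, because $S\to c|\cos\omega|$ there. In neither case can $\mathcal C$ be prolonged as a regular analytic curve. The curves $A\mathcal C$ and $\mathcal C$ share an arc, so $A\mathcal C=\mathcal C$.

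If $k<0$, then $A$ permutes the linearly independent endpoints $(\pm\mu_*,I(\mu_*))$, and so $A={\rm diag}(\pm1,1)$. If $k>0$, then $A$ preserves the asymptotic direction $(0,-1)$. Thus $I(a_1\mu)=a_2\mu+a_3I(\mu)$, where $a_1,a_2,a_3$ are the remaining entries of $A$. Evenness gives $a_2=0$, the value at $0$ gives $a_3=1$, and then $a_1=\pm1$.

Finally, a failure of (ii) would give infinitely many such matrices.
\end{proof}

\subsection{The moving frame and the lattice expression}

From now on $F$ is any admissible function. Parametrize the curve $F=1$ by $p(t)$, and let $\langle\cdot,\cdot\rangle$ be half the Hessian of $F$ at $p(t)$. By Euler's identity, $\langle p,p\rangle=1$ and $\langle p,p'\rangle=0$. By (i) we can choose an analytic parameter with $\langle p',p'\rangle=\iota$, where $\iota=\pm1$ is constant. Differentiating $dF_p(p')=0$ gives
\begin{equation}\label{frenet}
p''=-\iota p+\kappa p'
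\end{equation}
for an analytic function $\kappa$, the centro-affine curvature. If $\kappa$ were constant, then $p(t)=e^{tA}p(0)$ for some $A\neq0$, against (ii). So {\it $\kappa$ is not constant on any interval.}

For $\theta=(\theta_1,\theta_2)$ let $A_\pm(\theta)$ be the linear map taking $p(\theta_1)$ to $p(\theta_2)$ and $p'(\theta_1)$ to $\pm p'(\theta_2)$. Suppose that $\Phi$ vanishes on an open part of a plane. The curve $F=1$ contains no segment, so the plane is the graph of an invertible $A$ with $F\circ A=F$ on an open set. Such an $A$ respects our choice of parameter. Hence on some interval
\begin{equation}\label{sym}
Ap(t)=p(\tau\pm t),\qquad\kappa(t)=\pm\kappa(\tau\pm t),\qquad A=A_\pm(t,\tau\pm t).
\end{equation}

Write $v=x_1p(\theta_1)+y_1p'(\theta_1)$ and $w=x_2p(\theta_2)+y_2p'(\theta_2)$. Define $g(\theta)\in{\rm GL}_4(\R)$ by
$$g(\theta)(v,w)=(z_0,z_1,z_2,z_3)=(x_1+x_2,\ y_1,\ y_2,\ x_1-x_2).$$
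Let $e_0,\dots,e_3$ be the standard basis, and put
$$Q(z)=z_0z_3+\iota(z_1^2-z_2^2),\qquad a_T={\rm diag}(T^{-1},1,1,T).$$
A vector in a representation of $G$ has {\it weight} $j$ if $a_T$ multiplies it by $T^j$. By \eqref{frenet} we have $x_i'=\iota y_i$ and $y_i'=-x_i-\kappa y_i$. That is,
\begin{equation}\label{ode}
\partial_ig=(X_i+Y_i+\kappa(\theta_i)D_i)\,g\qquad(i=1,2),
\end{equation}
where $D_iz=-z_ie_i$ and
\begin{align*}
X_1z&=(0,-z_0/2,0,\iota z_1),& X_2z&=(0,0,-z_0/2,-\iota z_2),\\
Y_1z&=(\iota z_1,-z_3/2,0,0),& Y_2z&=(\iota z_2,0,z_3/2,0).
\end{align*}
The $X_i$ have weight $1$ and commute. The $Y_i$ have weight $-1$. Together they generate $\mathfrak{so}(Q)$. Put $u(s)=\exp(s_1X_1+s_2X_2)$. Conjugating \eqref{ode} by $a_T$, we obtain for bounded $s\in\R^2$
\begin{equation}\label{local}
a_Tg(\theta+s/T)=\big(u(s)+O(T^{-1})\big)\,a_Tg(\theta).
\end{equation}
The derivatives of the error term in $s$ of order at most $3$ are also $O(T^{-1})$.

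Identify $z$ with the matrix
$$\begin{pmatrix}z_3&z_1+z_2\\ \iota(z_2-z_1)&z_0\end{pmatrix},$$
whose determinant is $Q(z)$. Then $X_1+X_2$ is a row operation, $X_1-X_2$ is a column operation, and $a_T$ multiplies on both sides by ${\rm diag}(T^{1/2},T^{-1/2})$. Under ${\rm SL}_2\times{\rm SL}_2$ the spaces $\R^4$ and $\wedge^3\R^4$ are both $\R^2\otimes\R^2$, while $\wedge^2\R^4=V_+\oplus V_-$ is the sum of the symmetric squares of the two factors. Only the weights $-1,0,1$ occur. With $r_\pm=s_1\pm s_2$ we obtain two facts.

\smallskip
(A) For $\zeta$ in $\R^4$ or $\wedge^3\R^4$, the coordinate of weight $1$ of $u(s)\zeta$ is a polynomial of degree at most $1$ in each of $r_+,r_-$. Its largest coefficient has size $\asymp\|\zeta\|$.

(B) For $\zeta\in V_\pm$, the vector $u(s)\zeta$ depends only on $r_\pm$. Its coordinate of weight $1$ is a polynomial of degree at most $2$ whose largest coefficient has size $\asymp\|\zeta\|$. The lines of weight $-1$ in $V_+$ and $V_-$ are spanned, in some order, by $e_0\wedge(e_1\pm e_2)$.
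\smallskip

For $\zeta=\zeta_++\zeta_-\in\wedge^2\R^4$ we set
$$\|\zeta\|=\max(\|\zeta_+\|,\|\zeta_-\|),\qquad n(\zeta)=\min(\|\zeta_+\|,\|\zeta_-\|).$$

By linearity and a partition of unity, it suffices to prove Theorem 2 for $\psi\ge0$ supported in $\cS_1\times\cS_2\times\R$. Here $\cS_i$ is the open convex sector spanned by a short arc $p(J_i)$, with $J_i$ a compact interval. We fix $J=J_1\times J_2$. Take a continuous $\chi\ge0$ on $\R^2$ with compact support and integral $1$. Put
$$f(z,\theta)=\frac{z_0^2}{4}\,\chi(z_1,z_2)\,\psi\Big(\frac{z_0}2p(\theta_1),\frac{z_0}2p(\theta_2),Q(z)\Big)$$
for $z_0>0$, and $f=0$ otherwise. Then $f$ is continuous with compact support in $\R^4\times J$.

\medskip
{\bf Lemma 3.2.} {\it There is a function $\tilde\psi$ of the same kind as $\psi$ such that, uniformly in $\xi\in\R^4$,}
$$R^2\int_Jf(a_Rg(\theta)\xi,\theta)\,d\theta=\psi_R(\xi)+o\big(\tilde\psi_R(\xi)\big).$$

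\begin{proof}
On the support of the integrand, $x_i\asymp R$ and $y_i\ll1$. So if either the integral or $\psi_R(\xi)$ is non-zero, then $\xi=(\rho_1p(\sigma_1),\rho_2p(\sigma_2))$ with $\rho_i\asymp R$, and only $\theta=\sigma+O(1/R)$ contributes. With $d_i=\theta_i-\sigma_i$, Taylor's formula gives
$$x_i=\rho_i(1-\iota d_i^2/2)+O(R^{-2}),\qquad y_i=-\rho_id_i+O(R^{-1}).$$
Thus $z=a_Rg(\theta)\xi$ satisfies $Q(z)=\Phi(\xi)+O(1/R)$. It follows that $(\xi/R,\Phi(\xi))$ lies within $O(1/R)$ of the support of $\psi$, and that $z_0/2=\rho_i/R+O(1/R)$. Since $\int\chi(y_1,y_2)\,d\theta\sim(\rho_1\rho_2)^{-1}$, the lemma follows by uniform continuity.
\end{proof}

\section{Some preliminary lemmas}

Lemma 4.1 is due to Kleinbock and Margulis \cite[Proposition 3.4 and Theorem 5.2]{KM}. Lemma 4.2 combines Ratner's theorem \cite{Ra} with the linearization method of Dani and Margulis \cite{DM}, in the form given by Mozes and Shah \cite{MS} and Shah \cite[Theorem 4.1]{Sh1}. Lemmas 4.3 and 4.4 follow the method of Shah \cite{Sh2} and Yang \cite{Ya} for expanding translates of analytic curves. Lemmas 4.6 and 4.7 adapt the height inequalities of \cite{EMM1}.

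\medskip
{\bf Lemma 4.1.} {\it Fix $k\ge1$ and a finite-dimensional space $\mathcal F$ of real analytic functions on a connected open subset of $\R^2$. Every point is the centre of a ball $U$ for which the following hold with some $\gamma>0$.

{\rm(a)} For $h\in\mathcal F$ and $t>0$ we have $|\{\theta\in U:|h(\theta)|<t\sup_U|h|\}|\ll t^\gamma$.

{\rm(b)} Let $h$ be a ${\rm GL}_k(\R)$-valued map all of whose minors lie in $\mathcal F$. Suppose that $\sup_U\|h(\theta)(m_1\wedge\dots\wedge m_j)\|\ge\rho>0$ for all $1\le j\le k$ and all linearly independent $m_1,\dots,m_j\in\Z^k$. Then the set of $\theta\in U$ for which $h(\theta)\Z^k$ has a non-zero vector shorter than $t$ has measure $\ll_\rho t^\gamma$.}

\medskip
{\bf Lemma 4.2.} {\it Let $\nu$ be a probability measure on $G/\Gamma$, other than Haar measure, invariant under a non-trivial unipotent one-parameter subgroup. Then there are a compact set $C$ with $\nu(C)>0$, a finite-dimensional representation $V$ of $G$ without non-zero fixed vectors, and $\zeta\in V$ with $\inf_{\gamma\in\Gamma}\|\gamma\zeta\|>0$, with the following property.

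For all $\varepsilon>0$ and $d\ge1$ there are a number $N_0$ and an open set $\Psi\supset C$ such that, for every polynomial map $\Theta:\R^2\to G$ of degree at most $d$ and every square $B$, either $\sup_B\|\Theta(\theta)\gamma\zeta\|\le N_0$ for some $\gamma\in\Gamma$, or $|\{\theta\in B:\Theta(\theta)\Gamma\in\Psi\}|<\varepsilon|B|$.}
\medskip

In the references, $\zeta$ spans the top exterior power of the Lie algebra of a proper non-trivial connected subgroup, and $\Gamma\zeta$ is closed and discrete. Since the Lie algebra of $G$ is simple, this vector is not fixed by $G$. We have discarded its $G$-fixed component.

Write $\Delta=g_0\Z^4$ with $\det(g(\theta)g_0)>0$, and let $\hat g(\theta)\in G$ be the positive scalar multiple of $g(\theta)g_0$ with determinant $1$. It satisfies \eqref{ode} with $D_i$ replaced by $\hat D_i=D_i+\frac14$, and it satisfies \eqref{local}.

\medskip
{\bf Lemma 4.3.} {\it Let $V$ be a finite-dimensional representation of $G$ without non-zero fixed vectors. There is $N$ such that, for every square $B$ of side $r\le1$ in a fixed compact set, every $T\ge1$ and every $\zeta\in V$,}
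$$\sup_{\theta\in B}\|a_T\hat g(\theta)\zeta\|\gg Tr^N\|\zeta\| .$$

\begin{proof}
Let $\zeta\ne0$, and let $\zeta_j(\theta)$ be the component of weight $j$ of $\hat g(\theta)\zeta$. We claim that the $\zeta_j$ with $j\ge1$ cannot all vanish on a ball. Granting this, their supremum over a fixed ball is a norm on $V$, and the lemma follows from Lemma 4.1(a).

Suppose that they do vanish, and let $j\le0$ be maximal with $\zeta_j\not\equiv0$. The component of weight $j+1$ in \eqref{ode} gives $X_1\zeta_j=X_2\zeta_j=0$. For each $i$, the matrices $X_i$, $Y_i$ and the generator of $a_T$ span a copy of $\mathfrak{sl}_2$. Hence $j=0$ and $Y_i\zeta_0=0$. So $\zeta_0(\theta)$ is annihilated by $\mathfrak{so}(Q)$, and so is $\partial_1\zeta_0(\theta)$. The component of weight $0$ in \eqref{ode} reads
\begin{equation}\label{w0}
\partial_1\zeta_0=X_1\zeta_{-1}+\kappa(\theta_1)\hat D_1\zeta_0 .
\end{equation}

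Fix $\theta$ with $\zeta_0(\theta)\ne0$ and $\kappa(\theta_1)\ne0$. The $\mathfrak{so}(Q)$-module $\mathfrak{sl}_4/\mathfrak{so}(Q)$ is irreducible and non-trivial. As $\zeta_0$ is not fixed by $G$, the map $Z\mapsto Z\zeta_0$ embeds this module in $V$. Project \eqref{w0} equivariantly onto its image. We get a matrix $Z$ of weight $-1$ with
$$[X_1,Z]+\kappa(\theta_1)\hat D_1\in\mathfrak{so}(Q).$$
To a matrix $Z$ attach the quadratic form $Q(Zz,z)$, where $Q(\cdot,\cdot)$ is the bilinear form of $Q$. This map kills $\mathfrak{so}(Q)$. Our $Z$ gives a form $z_3(b_1z_1+b_2z_2)$, and $[X_1,Z]$ gives minus the derivative of that form along $X_1$. Therefore
$$\tfrac12b_1z_0z_3-\iota z_1(b_1z_1+b_2z_2)+\kappa(\theta_1)\big(\tfrac14Q(z)-\iota z_1^2\big)=0 .$$
The coefficient of $z_2^2$ gives $\kappa(\theta_1)=0$, a contradiction.
\end{proof}

{\bf Lemma 4.4.} {\it For every bounded continuous $h$ on $G/\Gamma\times J$,
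$$\lim_{R\to\infty}\int_Jh(a_R\hat g(\theta)\Gamma,\theta)\,d\theta=\int_J\int_{G/\Gamma}h(x,\theta)\,dx\,d\theta ,$$
where $dx$ is the Haar probability measure.}

\begin{proof}
Let $\nu_R$ be the distribution of $a_R\hat g(\theta)\Gamma$ for $\theta$ uniform in a fixed square. It suffices to show that $\nu_R$ tends to Haar measure. The family $\nu_R$ is tight, by Lemma 4.1(b) and Lemma 4.3 for $V=\wedge^j\R^4$, $1\le j\le3$. By \eqref{local}, every limit $\nu$ is invariant under $u(s)$.

Suppose that $\nu$ is not Haar measure. Take $C,V,\zeta$ from Lemma 4.2 and $N$ from Lemma 4.3. Divide the square into squares $B$ of side $\asymp R^{-1/(2N)}$. On each of them
\begin{equation}\label{big}
\sup_B\|a_R\hat g(\theta)\gamma\zeta\|\gg R^{1/2}\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

A suitable product of elementary matrices defines a polynomial map from a Euclidean space onto $G$. This map is a submersion at some point. After a translation in $G$ we can therefore lift $\hat g|_B$ analytically through it. Replace the lift by its Taylor polynomial of sufficiently large fixed degree. This gives a polynomial map $\Theta_B:\R^2\to G$ of bounded degree with $\Theta_B=(1+O(R^{-3}))\hat g$ on $B$. Hence $a_R\Theta_B=(1+O(R^{-1}))a_R\hat g$ on $B$.

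Apply Lemma 4.2 to $a_R\Theta_B$ with $\varepsilon=\nu(C)/2$. For large $R$, \eqref{big} excludes the first alternative. Summing the second over $B$ and letting $R\to\infty$ gives $\nu(C)\le\nu(C)/2$, a contradiction.
\end{proof}

Fix a compact rectangle $J'=J_1'\times J_2'$ of parameters containing $J$ in its interior. Let $\cK\subset{\rm GL}_2(\R)$ be a compact semialgebraic neighbourhood of $\{A_\pm(\theta):\theta\in J'\}$. Let $\Omega\subset\cO$ be a compact semialgebraic neighbourhood of $p(J_2')$.

\medskip
{\bf Lemma 4.5.} {\it There are a finite non-empty set $\cA\subset\cK$ and $0<c_0\le1$ such that, for $A\in\cK$ and $0\le\eta\le1$, the set
$$\mathcal E(A,\eta)=\{t\in J_1':\ Ap(t)\in\Omega,\ |F(Ap(t))-1|\le\eta\}$$
satisfies $|\mathcal E(A,\eta)|\,\dist(A,\cA)\ll\eta^{c_0}$.}

\begin{proof}
If $\mathcal E(A,0)$ contains an interval, then \eqref{sym} holds. By analytic continuation the identity for $\kappa$ holds within a fixed positive distance of that interval. Suppose there were infinitely many such $A$. By compactness we would find one sign, one point $t$, and distinct $\tau_n$ with $\kappa(\tau_n\pm t)=\pm\kappa(t)$, the points $\tau_n\pm t$ lying in a compact parameter interval. Then $\kappa$ would be constant. So these $A$ lie in a finite set $\cA$.

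The set of $(A,t,\ell,\eta)$ with $\ell\ge0$ and $[t,t+\ell]\subset\mathcal E(A,\eta)$ is compact and subanalytic. On it, $\ell\dist(A,\cA)$ vanishes wherever $\eta$ does. \L ojasiewicz's inequality \cite[Theorem 6.4]{BM} gives $\ell\dist(A,\cA)\ll\eta^{c_0}$. Finally, the sets $\mathcal E(A,\eta)$ are fibres of a compact subanalytic set, so they have a bounded number of components \cite[Theorem 3.14]{BM}.
\end{proof}

For a rational subspace $W$ of dimension $j$, let $\hgt(W)$ be the covolume of $W\cap\Delta$ in $W$. Let $W(T,\theta)\in\wedge^j\R^4$ be the exterior product of a basis of $a_Tg(\theta)(W\cap\Delta)$. Then $\|W(T,\theta)\|\gg\hgt(W)/T\gg1/T$. Put
$$\alpha_j(T,\theta)=\max_{\dim W=j}\|W(T,\theta)\|^{-1},\qquad\beta=\alpha_1+\alpha_3 .$$
For a set $\cP$ of planes, $\alpha_2^\cP$ denotes the same maximum over the rational planes outside $\cP$. By \eqref{local}, these functions change by bounded factors when $T$ changes by a bounded factor or $\theta$ changes by $O(1/T)$.

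At any $(T,\theta)$ we have the standard inequality $\|W\cap W'\|\,\|W+W'\|\ll\|W\|\,\|W'\|$; see \cite[Lemma 5.6]{EMM1}. So if $W\ne W'$ both have dimension $j$ and $\|W\|\ge\|W'\|$, then
\begin{equation}\label{second}
\|W\|^{-1}\ll\alpha_2^{1/2}\quad(j=1,3),\qquad\|W\|^{-1}\ll1+\beta\quad(j=2).
\end{equation}

{\bf Lemma 4.6.} {\it Fix $1<q<2$, $0<\sigma<1$, $0<b\le1/4$ and $\eta>0$, and put
$$\varphi_0(\zeta)=\|\zeta\|^{-1+b/2}\,n(\zeta)^{-b}.$$
Let $L$ be sufficiently large, let $T$ be sufficiently large in terms of $L$, let $B$ be a square of side $1/T$, and let $\theta_0\in B$. Then, uniformly in $\cP$,
\begin{align}
\Av_B\,\beta(LT,\theta)^q&\le\eta\,\beta(T,\theta_0)^q+O_L\big(\alpha_2(T,\theta_0)^{q/2}\big),\label{c1}\\
\Av_B\,\alpha_2^\cP(LT,\theta)^\sigma&\le\eta\,\alpha_2^\cP(T,\theta_0)^\sigma+O_L\big(1+\beta(T,\theta_0)^\sigma\big).\label{c2}
\end{align}
If $W$ is a rational plane and $\zeta=W(T,\theta_0)$ satisfies $n(\zeta)\ge\|\zeta\|^{3/2}$, then}
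\begin{equation}\label{c3}
\Av_B\,\varphi_0(W(LT,\theta))\le\eta\,\varphi_0(\zeta).
\end{equation}

\begin{proof}
Let $s$ range over a bounded set and let $\|\zeta\|=1$. Then $L^{-1}\ll\|a_Lu(s)\zeta\|\ll L$. For $t$ in this range, the set where $\|a_Lu(s)\zeta\|\le t$ has measure $\ll(t/L)\log L$ in case (A) and $\ll(t/L)^{1/2}$ in case (B). Summing over dyadic $t$ gives, respectively,
$$\int\|a_Lu(s)\zeta\|^{-q}ds\ll L^{q-2}\log L,\qquad\int\|a_Lu(s)\zeta\|^{-\sigma}ds\ll(L^{\sigma-1}+L^{-\sigma})\log L .$$
Both bounds tend to $0$. By \eqref{local}, with $\zeta=W(T,\theta_0)$ and $s=T(\theta-\theta_0)$,
\begin{equation}\label{err}
W(LT,\theta)=a_Lu(s)\zeta+O(L\|\zeta\|/T).
\end{equation}
For large $T$ the error changes the norm by a factor at most $2$. Apply this to the subspace attaining each maximum at $(T,\theta_0)$, and apply \eqref{second} to all the others. This gives \eqref{c1} and \eqref{c2}.

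For \eqref{c3}, note that $\varphi_0(\zeta)$ is the smaller of the two products $\|\zeta_\pm\|^{-1+b/2}\|\zeta_\mp\|^{-b}$. Along $a_Lu(s)\zeta$ the two factors of either product depend on the separate variables $r_+$ and $r_-$. So the second integral bound applies to each factor. Moreover $n(\zeta)\ge\|\zeta\|^{3/2}\gg\|\zeta\|T^{-1/2}$. Hence for large $T$ the error in \eqref{err} changes the norm of each component by a factor at most $2$.
\end{proof}

{\bf Lemma 4.7.} {\it Fix $1<q<2$ and $0<\sigma<1$.

{\rm(a)} The integral of $\beta(T,\theta)^q+\alpha_2(T,\theta)^\sigma$ over any fixed compact set is bounded for $T\ge1$.

{\rm(b)} Let $T\ge T'$ with $T'$ large, and let $B$ be a square of side $1/T'$. Let $W_B$ be a plane attaining $\alpha_2(T',\cdot)$ at the centre of $B$. Then}
$$\int_B\alpha_2^{\{W_B\}}(T,\theta)^\sigma\,d\theta\ll\int_B\big(1+\beta^{3/2}+\alpha_2^{4/5}\big)(T',\theta)\,d\theta .$$

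\begin{proof}
Take $q/2<\sigma'<1$ and put $H=\beta^q+\alpha_2^{\sigma'}+(\alpha_2^\cP)^\sigma$. Use Lemma 4.6 with $\eta=1/4$ and an integer $L$. Its error terms involve lower powers of $\beta$ and $\alpha_2$ than those in $H$, so their sum is at most $H/4+O(1)$. Averaging over $\theta_0$ gives
\begin{equation}\label{iter}
\Av_BH(LT,\theta)\le\tfrac12\Av_BH(T,\theta)+O(1)
\end{equation}
for all large $T$ and all squares of side $1/T$. Divide the square into $L^2$ equal squares and iterate. We get
$$\Av_BH(T,\theta)\ll1+\Av_BH(T',\theta)$$
for $T\ge T'$ and squares $B$ of side $1/T'$. For (a), take $\cP$ empty and $T'$ fixed. For (b), take $q=3/2$, $\sigma'=4/5$ and $\cP=\{W_B\}$. By \eqref{second} we have $\alpha_2^\cP(T',\theta)\ll1+\beta(T',\theta)$ on $B$.
\end{proof}

\section{Proof of the theorems}

To apply Lemma 4.4 to a lattice point count we need a moment of $\alpha_2$ of order greater than $1$. As in \cite{EMM2}, the obstacle comes from planes on which $Q$ nearly vanishes, that is, planes for which $n(\zeta)$ is much smaller than $\|\zeta\|$.

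Let $\cN$ be the set of rational planes $W$ which are graphs of matrices $A\in\cK$ with $\dist(A,\cA)\le\hgt(W)^{-3}$. Distinct rational planes of height at most $2h$ are at distance $\gg h^{-2}$ in the Grassmannian. Hence
\begin{equation}\label{sparse}
\#\{W\in\cN:\ h<\hgt(W)\le2h\}\ll1 .
\end{equation}
These planes will be counted directly in Section 5.3.

\subsection{The measure of the nearly null planes}

{\bf Lemma 5.1.} {\it For $T,K\ge1$ let $\mathcal M(T,K)$ be the set of $\theta\in J'$ for which some rational plane $W\notin\cN$ satisfies
\begin{equation}\label{null}
\|W(T,\theta)\|\le K^{-1},\qquad n(W(T,\theta))\le K^{-3/2}.
\end{equation}
Then $|\mathcal M(T,K)|\ll K^{-1-c_1}$ for some $0<c_1\le1/2$.}

\begin{proof}
We may assume that $K$ is large and $K\ll T$. Put $\delta=c_0/20$.

\smallskip
{\it Case 1: $K>T^{1-\delta}$.} By \eqref{null} we have $\hgt(W)\ll T^\delta$, which leaves $O(T^{6\delta})$ planes. The vector $W(1,\theta)$ has norm $\gg1$, and its components of weights $0$ and $1$ are $O(1/K)$. So $e_0$ is within $O(1/K)$ of the plane $g(\theta)W$.

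By the second condition in \eqref{null}, one of the two components of weight $-1$ described in (B) is $O(TK^{-3/2})=O(T^{-1/3})$. So $g(\theta)W$ is within $O(T^{-1/3})$ of the span of $e_0$ and $e_1\pm e_2$. The preimage of this span under $g(\theta)$ is the graph of $A_\pm(\theta)$. Also $g(\theta)^{-1}e_0=\frac12(p(\theta_1),p(\theta_2))$. Therefore $W$ is the graph of some $A\in\cK$, and
$$Ap(\theta_1)=p(\theta_2)+O(1/K).$$
Thus $\theta_1\in\mathcal E(A,O(1/K))$, and for each $\theta_1$ the possible $\theta_2$ have measure $O(1/K)$. Since $W\notin\cN$, we have $\dist(A,\cA)\gg T^{-3\delta}$. Lemma 4.5 gives
$$|\mathcal M(T,K)|\ll T^{9\delta}K^{-1-c_0}\ll K^{-1-c_0/2}.$$

{\it Case 2: $K\le T^{1-\delta}$.} Put
$$D=K^{\delta/4},\qquad T'=\frac{T}{KD^{1/2}} .$$
Since $T\ge K^{1+\delta}$, we have $T'\ge D^3$. Take a grid of squares of side $1/T'$. Let $\mathcal U$ be the union of the squares which meet $\mathcal M(T,K)$.

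We first bound $|\mathcal U|$. If \eqref{null} holds at one point of a square, then by \eqref{local} at every point of that square
$$\|W(T',\theta)\|\ll D^{1/2},\qquad n(W(T',\theta))\ll D^{1/2}(K^{-1/2}+1/T')\ll D^{-3/2}.$$
Let $\Pi_\pm$ multiply $V_\pm$ by $D$ and $V_\mp$ by $D^{-1}$. For $\theta\in\mathcal U$, one of the two lattices
$$\Pi_\pm\,a_{T'}g(\theta)\big({\wedge^2}\Delta\big)\subset\wedge^2\R^4$$
has a non-zero vector of length $O(D^{-1/2})$.

The group $G$ acts on $\wedge^2\R^4$ as the identity component of ${\rm SO}(3,3)$. So it has no non-zero fixed vector in $\wedge^j(\wedge^2\R^4)$ for $1\le j\le5$. On these spaces $\Pi_\pm$ contracts by a factor at most $D^3\le T'$, and $\det\Pi_\pm=1$. By Lemma 4.3, the hypothesis of Lemma 4.1(b) holds with $\rho\gg1$. The space $\mathcal F$ spanned by the minors of $\wedge^2g(\theta)$ does not depend on $T'$ or $D$. Hence
\begin{equation}\label{rare}
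|\mathcal U|\ll K^{-c_2}\qquad\text{for some }0<c_2\le1 .
\end{equation}

Now let $B$ be a square of $\mathcal U$, and let $W_B$ be as in Lemma 4.7(b). If \eqref{null} holds at $\theta\in B$ with $W\ne W_B$, then $\alpha_2^{\{W_B\}}(T,\theta)\ge K$. Take $\sigma=1-c_2/12$. By Lemma 4.7(b), these $\theta$ have total measure
\begin{equation}\label{others}
\ll K^{-\sigma}\int_{\mathcal U}\big(1+\beta^{3/2}+\alpha_2^{4/5}\big)(T',\theta)\,d\theta\ll K^{-\sigma}|\mathcal U|^{1/6}\ll K^{-1-c_2/12}.
\end{equation}
Here we used H\"older's inequality, Lemma 4.7(a) with exponents $9/5$ and $24/25$, and \eqref{rare}.

It remains to treat $W=W_B$. Let $\theta_0$ be the centre of $B$ and $\zeta=W_B(T',\theta_0)$. Suppose that $\|\zeta_+\|=\|\zeta\|$; the other case is the same. Let $h(s)$ be the coordinate of weight $1$ in $V_+$ of $W_B(T',\theta_0+s/T')/\|\zeta\|$. By (B) and \eqref{local}, $h$ is bounded in $C^3$ and
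$$\max_{0\le j\le2}|\partial^jh/\partial r_+^j|\gg1$$
at every point. On each line $r_-={\rm const}$, the range therefore splits into $O(1)$ intervals on each of which one of these derivatives has size $\gg1$. So $|\{s:|h(s)|\le t\}|\ll t^{1/2}$.

The condition $\|W_B(T,\theta)\|\le1/K$ implies
$$|h|\ll\frac{T'}{KT\|\zeta\|}=\frac{\alpha_2(T',\theta_0)}{K^2D^{1/2}} .$$
Summing over $B$ and using Lemma 4.7(a), we find that these $\theta$ have total measure
$$\ll K^{-1}D^{-1/4}\int_{\mathcal U}\alpha_2(T',\theta)^{1/2}\,d\theta\ll K^{-1-\delta/16}.$$
Together with \eqref{others} this proves the lemma.
\end{proof}

\subsection{A moment of order greater than one}

We now give extra weight to the planes that are close to being null. Height functions modified in this spirit were used by Kim \cite{Ki} for ternary forms.

\medskip
{\bf Lemma 5.2.} {\it Put $b=c_1/2$. Then $\int_J\alpha_2^\cN(R,\theta)^{1+b/2}\,d\theta\ll1$ for $R\ge1$.}

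\begin{proof}
Define
$$\varphi(\zeta)=\|\zeta\|^{-1+b/2}\max\big(n(\zeta),\|\zeta\|^{3/2}\big)^{-b}=\min\big(\varphi_0(\zeta),\|\zeta\|^{-1-b}\big).$$
Then $\varphi(\zeta)\ge\|\zeta\|^{-1-b/2}$ for $\|\zeta\|\le1$. Let $\varphi^*(T,\theta)$ be the supremum of $\varphi(W(T,\theta))$ over the rational planes $W\notin\cN$. Let $\omega(T,\theta)$ be the supremum of $\|W(T,\theta)\|^{-1-b}$ over those of them which satisfy
$$n(W(T,\theta))<\|W(T,\theta)\|^{3/2}\le1,$$
and let $\omega=0$ if there are none. By Lemma 5.1, summing over $K=1,2,4,\dots$,
\begin{equation}\label{source}
\int_{J'}\omega(T,\theta)\,d\theta\ll\sum_KK^{1+b}K^{-1-c_1}\ll1 .
\end{equation}

Take $L,T,B,\theta_0$ as in Lemma 4.6, with $\eta=1/4$ and $L$ an integer. Let $W_1$ attain $\alpha_2^\cN(T,\theta_0)$, and put $\zeta=W_1(T,\theta_0)$. If $n(\zeta)\ge\|\zeta\|^{3/2}$, then $\varphi(\zeta)=\varphi_0(\zeta)$ and \eqref{c3} applies. Otherwise $\varphi(W_1(LT,\theta))\ll_L1+\omega(T,\theta_0)$ on $B$. All other planes outside $\cN$ are covered by \eqref{second}. Hence
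$$\Av_B\,\varphi^*(LT,\theta)\le\tfrac14\varphi^*(T,\theta_0)+O_L\big((1+\beta^{1+b}+\omega)(T,\theta_0)\big).$$
Put $H=\beta^{3/2}+\alpha_2^{4/5}+\varphi^*$. Since $1+b<3/2$, we get as in \eqref{iter}
$$\int_BH(LT,\theta)\,d\theta\le\frac12\int_BH(T,\theta)\,d\theta+O\Big(\int_B(1+\omega(T,\theta))\,d\theta\Big).$$

Fix a large $T_0$, and cover $J$ by squares of a grid of side $1/T_0$, all contained in $J'$. Let $I_k$ be the integral of $H(L^kT_0,\theta)$ over their union. Summing the last inequality over subsquares and using \eqref{source} gives $I_{k+1}\le I_k/2+O(1)$. So $I_k$ is bounded. This proves the lemma for $R=L^kT_0$, and hence for all $R\ge1$.
\end{proof}

\subsection{Proof of Theorem 2}

Fix a large $h$. Let $\Delta_h$ be the set of points of $\Delta$ which lie in no plane of $\cN$ of height at most $h$. Put
$$S(\theta)=\sum_{\xi\in\Delta}f(a_Rg(\theta)\xi,\theta).$$
Let $S_h$ be the same sum over $\Delta_h$. Let $S^*$ be the sum over $\Delta_{CR}$, where $C$ is a large constant. For large $R$ we have $S^*\le S_h\le S$. By Lemma 4.4 and Siegel's mean value formula \cite{Sie},
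\begin{equation}\label{siegel}
\lim_{K\to\infty}\lim_{R\to\infty}\int_J\min(S,K)\,d\theta=\mathfrak m:=\frac1{{\rm covol}(\Delta)}\int_J\int_{\R^4}f(g(\theta)\xi,\theta)\,d\xi\,d\theta .
\end{equation}

If $S(\theta)\ne S_h(\theta)$, then $(p(\theta_1),p(\theta_2))$ is within $O(1/R)$ of one of finitely many planes. These points form an analytic surface which lies in no plane. So such $\theta$ have measure $o(1)$, and \eqref{siegel} gives
\begin{equation}\label{lower}
\liminf_{R\to\infty}\int_JS_h\,d\theta\ge\mathfrak m .
\end{equation}

For the upper bound, let $W$ be the span of the $\xi\in\Delta$ which contribute to $S(\theta)$. If $W\neq0$, the lattice $a_Rg(\theta)(W\cap\Delta)$ has $\dim W$ independent vectors of bounded length. So $S(\theta)\ll\|W(R,\theta)\|^{-1}$ and $\hgt(W)\ll R$. If $W\in\cN$, then $S^*(\theta)=0$. In all cases, therefore,
$$S^*(\theta)\ll1+\beta(R,\theta)+\alpha_2^\cN(R,\theta).$$
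By Lemmas 4.7(a) and 5.2, the functions $S^*$ are uniformly integrable. So \eqref{siegel} gives $\limsup\int_JS^*d\theta\le\mathfrak m$.

A rational plane $W$ contains $O(R^2/\hgt(W)+R)$ points of $\Delta$ of length $O(R)$. By Lemma 3.2 each of them contributes $O(R^{-2})$ to $\int_JS\,d\theta$. So \eqref{sparse} gives
$$\int_J(S_h-S^*)\,d\theta\ll\frac1h+\frac{\log R}R .$$
With \eqref{lower} we obtain
\begin{equation}\label{Sh}
\int_JS_h\,d\theta=\mathfrak m+O(1/h)+o(1).
\end{equation}

Apply \eqref{Sh} and Lemma 3.2 first to a test function equal to $1$ on the support of $\tilde\psi$. This shows that $\sum_{\Delta_h}\tilde\psi_R\ll R^2$. Applying them to $\psi$ now gives
\begin{equation}\label{count}
\sum_{\xi\in\Delta_h}\psi_R(\xi)=\big(\mathfrak m+O(1/h)+o(1)\big)R^2 .
\end{equation}
Since $\det a_R=1$ and $\int\tilde\psi_R\ll R^2$, integrating Lemma 3.2 over $\xi\in\R^4$ shows that the main term of \eqref{main} is $\mathfrak mR^2+o(R^2)$.

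It remains to compare $\Delta_h$ with the set of non-trivial points. By \eqref{sym} and Lemma 4.5, a trivial point in $\cS_1\times\cS_2$ lies in a rational plane which is the graph of an element of $\cA$. So for large $h$ it is not in $\Delta_h$.

Conversely, let $W$ be one of the finitely many planes removed in $\Delta_h$. The function $\Phi$ is analytic on the convex set $W\cap(\cS_1\times\cS_2)$. If it vanishes identically there, all lattice points of this set are trivial. Otherwise its zero set has measure zero in $W$. Since $\psi_R(\xi)\ne0$ forces $\Phi(\xi/R)\ll R^{-2}$, the plane then contributes $o(R^2)$.

Thus the left sides of \eqref{main} and \eqref{count} differ by $o(R^2)$. Letting $h\to\infty$ proves Theorem 2.\hfill$\Box$

\subsection{Proof of the Corollary and Theorem 1}

In the coordinates $v=\sqrt E\,p(t)$, the area element is $dE\,d\nu(t)$ with $d\nu=\frac12|\det(p,p')|\,dt$. The sector $\cS$ has $\nu$-measure $\varrho$. Consequently
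\begin{equation}\label{vol}
R^{-2}\int_{\R^4}\psi_R\,d\xi\to\int\psi\big(\sqrt Ep(t_1),\sqrt Ep(t_2),y\big)\,dE\,d\nu(t_1)\,d\nu(t_2)\,dy .
\end{equation}
Let $F_0$ be continuous and homogeneous of degree $0$. The set defined by
\begin{equation}\label{set}
v,w\in\cS,\qquad\tfrac12<F(v)\le1,\qquad a<y+F_0(v)-F_0(w)<b
\end{equation}
has mass $\frac12\varrho^2(b-a)$ for the measure in \eqref{vol}, and its boundary has mass zero. So we may approximate its indicator function from above and below in Theorem 2. We take $R=\sqrt X$.

For the Corollary, let $\Delta=\Z^4$ and $F_0=0$. The number of non-trivial pairs in $\cS\times\cS$ with $X/2<F(v)\le X$ and $a<\Phi<b$ is then $\frac12\varrho^2(b-a)X+o(X)$. Letting $(a,b)$ shrink to $0$ shows that only $o(X)$ non-trivial pairs have $\Phi=0$. All trivial pairs have $\Phi=0$. Summing over dyadic ranges proves the Corollary.

For Theorem 1, take $F$ and $F_0$ from \eqref{spec}, and $\cS=\{0\le v_1\le v_2\}\setminus\{0\}$. By Lemma 3.1, $F$ is admissible. By \eqref{spec}, the area $\varrho$ is the constant in (1.1). The points $(m,l+\frac12)$ form the set $\cS\cap(L_1\setminus L_2)$, where $L_1=\Z\times\frac12\Z$ and $L_2=\Z^2$. Apply Theorem 2 to the four lattices $L_i\times L_j$. By Lemma 3.1 they have the same trivial pairs wherever they overlap, and in $\cS\times\cS$ these are exactly the pairs $v=w$. By inclusion and exclusion, \eqref{main} holds for $(L_1\setminus L_2)^2$ with density $(2-1)^2=1$.

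The error $O(|v|^{-1})$ in \eqref{spec} is absorbed in the approximation of \eqref{set}. Hence the number of pairs $i\ne j$ with $X/2<\lambda_i\le X$ and $a<\lambda_i-\lambda_j<b$ is $\frac12\varrho^2(b-a)X+o(X)$. Summing over dyadic ranges proves Theorem 1.\hfill$\Box$

\end{document}
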